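\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]

\def\GL{\mathrm{GL}}
\def\op{\mathrm{op}}
\def\tame{\mathrm{tame}}
\def\id{\mathrm{id}}
\def\1{\mathbf{1}}
\def\bA{\mathbb{A}}
\def\bB{\mathbb{B}}
\def\bL{\mathbb{L}}
\def\bW{\mathbb{W}}
\def\bU{\mathbf{U}}
\def\cB{\mathcal{B}}
\def\cF{\mathcal{F}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cW{\mathcal{W}}
\def\ve{\varepsilon}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Shv}{Shv}
\DeclareMathOperator{\Isoc}{Isoc}
\DeclareMathOperator{\Loc}{Loc}
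\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\ind}{ind}

\begin{document}
\title[GALOIS DISTINGUISHED]{Galois distinguished depth zero representations of reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/F$ be the unramified quadratic extension of a non-Archimedean local field and $H$ an unramified reductive group over $F$.
We describe the Galois periods of all depth zero representations of $H(E)$, for all extended pure inner forms of $H$ at once.
Namely, the tame categorical local Langlands correspondence of Zhu sends the period sheaf to the direct image of the structure sheaf under base change from Prasad's group $H^{\op}$.
This is a categorical form of the conjecture of Prasad in depth zero, and it requires no genericity or temperedness.
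For $\GL_m(D)\subset\GL_{2m}(E)$, the structure sheaf is replaced by a line bundle of order two.
\end{abstract}
\maketitle

\section*{Introduction}
Let $E/F$ be a quadratic extension of non-Archimedean local fields, $H$ a quasi-split connected reductive group over $F$ and $G=\Res_{E/F}H_E$.
The problem of Galois distinction is to determine $\Hom_{H(F)}(\pi,\1)$ for the irreducible smooth representations $\pi$ of $G(F)=H(E)$.
One can ask the same for the inner forms of $H$ and for the higher Ext groups.
We express all these spaces in terms of $L$-parameters when $\pi$ has depth zero and both $H$ and $E/F$ are unramified.

The model case is $H=\GL_n$.
Flicker and Rallis predicted that distinguished representations come from the unitary group by base change.
For generic representations this follows from the classification of Matringe \cite{Mat}.
Suzuki \cite{Suz} treated $\GL_m(D)\subset\GL_{2m}(E)$, where $D$ is the quaternion division algebra.
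There, a generic representation is distinguished if its parameter is an unstable base change and a certain quadratic character $\eta$ of the component group is trivial, but the converse fails.
For general $H$, Prasad \cite{Pra} defined a group $H^{\op}$ and conjectured a multiplicity formula in terms of the fibers of a base change map from $H^{\op}$ to $G$.
Suzuki asked how this conjecture extends to groups which are not quasi-split.

Prasad's formula concerns generic $L$-packets.
The results towards it treat special groups or special representations; see \cite{Lu} for $\mathrm{GSp}_4$, \cite{Zha} for regular supercuspidal representations and \cite{BP} for square-integrable ones.
A statement covering all representations is suggested by the relative Langlands duality of Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV}.
In the categorical local Langlands correspondence \cite{FS,Zhu}, the representations of the groups $G_b(F)$, for $b$ in the Kottwitz set $B(G)$, are glued into one category.
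It should be equivalent to the category of ind-coherent sheaves on the stack $\Loc_G$ of $L$-parameters.
The Schwartz spaces of the Galois symmetric spaces glue to an object $\cP$, the \textit{period sheaf}, and one expects the following.
\begin{quote}\textbf{Statement.}
The period sheaf corresponds to $bc_*\cO$, where $bc\colon\Loc_{H^{\op}}\to\Loc_G$ is the base change map.
\end{quote}
Local conjectures of this type were formulated by Takaya and Lin \cite{TL}.
They verified them for the Iwasawa--Tate period and, assuming the categorical correspondence for $\GL_2$, for the Hecke period.

For unramified groups, Zhu \cite{Zhu} constructed the depth zero part $\bL$ of the categorical correspondence, using sheaves on the stack of isocrystals.
We define $\cP$ on this stack in section 3.
From now on, $\Loc$ denotes the stack of tame parameters.
We prove:

\begin{thm}\label{thm:intro}
Suppose that $H$ and $E/F$ are unramified.
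Then the depth zero part of the period sheaf satisfies
\[
\bL(\cP^{\tame})\cong bc_*\cO_{\Loc_{H^{\op}}}.
\]
In particular, let $b\in B(G)$ be basic, $\pi$ an irreducible depth zero representation of $G_b(F)$ and $\cF_\pi$ the ind-coherent sheaf attached to $\pi^\vee$.
For all $i\geq0$,
\[
\bigoplus_{b'}\Ext^i_{H_{b'}(F)}(\pi,\1)\cong\Ext^i(bc_*\cO,\cF_\pi),
\]
where $b'$ runs over the elements of $B(H)$ with image $b$.
\end{thm}

There is no restriction on the type of $H$ or on the residue characteristic.
We deduce that the multiplicity of a generic depth zero representation is at most the degree of base change, with equality if no other irreducible representation has the same cuspidal support (Corollary \ref{cor:generic}).
We also answer Suzuki's question in depth zero.
The character $\eta$ is the fiber of a line bundle on $\Loc_{\mathrm{U}_{2m}}$, and this line bundle governs $\GL_m(D)$-distinction (Corollary \ref{cor:quaternion}).
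We do not treat ramified extensions or positive depth.

The equivalence $\bL$ is the trace of Frobenius of Bezrukavnikov's equivalence for the monodromic affine Hecke category $A$.
We quote both equivalences; Remark \ref{rem:sources} records what their proofs rest on.
Our observation is that the Frobenius of $E$ has two square roots among the \textit{anti}-automorphisms of $A$.
One is $g\mapsto\sigma(g)^{-1}$, with $\sigma$ the Frobenius of $F$, and the other comes from the $L$-group of $H^{\op}$.
Each square root determines an object of the trace.
We show that these objects are $\cP^{\tame}$ and $bc_*\cO$, and we compare them through Whittaker sheaves.

Several ingredients have predecessors.
The expectation that periods are traces of Frobenius on categories of sheaves belongs to the framework of \cite{BZSV,Gai2}.
The module which we use is a categorical version of the involution module of Lusztig and Vogan \cite{LV}, and the analogous problem over finite fields was studied by Lusztig \cite{Lus}.
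The signs in section 4.1 go back to Lusztig and Yun \cite{LY}.
Section 4.3 adapts the double centralizer argument of \cite{Bez,DT2} and a coherence criterion from \cite{BNP2}.

The paper is organized as follows.
Section 1 sets up the notation for sheaves and traces.
Section 2 states the results which we quote on the local Langlands correspondence.
In section 3, we construct the period sheaf and express it as a trace.
In section 4, we compare the two square roots.
The last section contains the main theorem and its consequences.

\section{Preliminaries}
The field $F$ has arbitrary characteristic, uniformizer $\varpi$ and residue field $k_F$ of order $q$.
Let $\breve F$ be its completed maximal unramified extension, with residue field $k$ and Frobenius $\sigma$, and let $E\subset\breve F$ be the quadratic extension.
The coefficient field is $\Lambda=\overline{\mathbb{Q}}_\ell$ with $\ell\nmid q$, and we fix $\sqrt q\in\Lambda$.
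The group $H$ is unramified and pinned.
Categories of sheaves are presentable stable $\Lambda$-linear $\infty$-categories, and functors between them preserve colimits.

\subsection{Sheaves and isocrystals}
We use the sheaf theory $\Shv$ on perfect prestacks over $k$ from \cite[Section 10]{Zhu}.
It has pullbacks $g^!$, a tensor product with unit $\omega$, and direct images $g_*$ for ind-finitely presented $g$, satisfying base change and the projection formula.
If $g$ is a torsor under a connected pro-unipotent group, then $g^!$ is fully faithful and its right adjoint $g_\flat$ commutes with these three operations.

Let $LH$ be the loop group, $I$ the standard Iwahori subgroup and $I^+$ its pro-unipotent radical.
The affine Hecke category $A$ consists of the sheaves on $I^+\backslash LH/I^+$ which are monodromic for the torus $I/I^+$.
The projection $\Av$ onto monodromic sheaves is right adjoint to their inclusion, and is given by convolution with the unit of $A$.

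The stacks of isocrystals and the norm map are
\[
\Nm\colon\Isoc_H=LH/\Ad_\sigma LH\longrightarrow\Isoc_G=LH/\Ad_{\sigma^2}LH,\qquad x\mapsto x\sigma(x).
\]
Their sets of points are $B(H)$ and $B(G)$.
For $b\in B(G)$, let $i_b$ be the inclusion of the corresponding stratum.
Sheaves on this stratum are complexes of smooth representations of $G_b(F)$.
Let $\Shv^{\tame}(\Isoc_G)$ consist of the sheaves $\cF$ such that every $i_b^!\cF$ has depth zero, and let $\cF\mapsto\cF^{\tame}$ be the right adjoint of its inclusion.
If $b$ is basic, then $i_b$ is closed and $i_{b*}$ is left adjoint to $i_b^!$.
Hence $i_b^!(\cF^{\tame})$ is the depth zero part of $i_b^!\cF$.

\subsection{Traces and square roots}\label{subsec:traces}
For a monoidal category $\bA$ and a bimodule $N$, set $\Tr(\bA,N)=\bA\otimes_{\bA\otimes\bA^{\mathrm{rev}}}N$.
If $N$ is $\bA$ with one action twisted by an automorphism $\Phi$, we write $\Tr(\bA,\Phi)$.
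Let $M$ be a dualizable left $\bA$-module, with unit and counit
\[
u\in M^\vee\otimes_{\bA}M=\Tr(\bA,M\otimes M^\vee),\qquad e\colon M\otimes M^\vee\to\bA.
\]
For a $\Phi$-semilinear endofunctor $t$ of $M$, the \textit{class} $[M,t]\in\Tr(\bA,\Phi)$ is the image of $u$ under the functor induced by $e\circ(t\otimes\id)$.
It depends only on the equivalence class of $(M,t)$.

Let $\phi$ be an automorphism of a monoidal category $C$.
A \textit{square root} of $\phi$ is an anti-automorphism $\tau$ of $C$ together with a monoidal isomorphism $\tau^2\cong\phi$.
Let $\Phi(a\otimes a')=\phi(a')\otimes a$ on $C\otimes C$, and let $M_\tau$ be the category $C$ with the action
\[
(a\otimes a')\cdot m=a\,m\,\tau(a').
\]
Then $\tau$ is a $\Phi$-semilinear endofunctor of $M_\tau$.

Square roots arise as follows.
Let $U\to Z$ be a morphism of stacks, with automorphisms $s,\phi$ and an isomorphism $s^2\cong\phi$.
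On the convolution category of $U\times_ZU$, the automorphism $s$ followed by the exchange of the two factors is a square root $\tau$ of $\phi$.
Set
\begin{equation}\label{eq:pattern}
Y=Z\times Z,\quad \bU=U\times U,\quad \Phi(z_1,z_2)=(\phi z_2,z_1),\quad h(z)=(sz,z).
\end{equation}
The map $h\colon Z\to Y$ intertwines $s$ and $\Phi$, so it induces a map of fixed point stacks $Z^s\to Y^\Phi=Z^\phi$.
The isomorphism
\[
Q:=\bU\times_YZ\longrightarrow U\times_ZU,\qquad (u_1,u_2,z)\mapsto(u_1,su_2),
\]
identifies the sheaves on $Q$, with their convolution action and their natural automorphism, with $(M_\tau,\tau)$.

From now on $U\to Z$ is the map of classifying stacks $BI^+\to BLH$, with $s=\sigma$ and $\phi=\sigma^2$.
Thus $\bA=A\otimes A$ is the affine Hecke category of $G$ and $\Phi$ is its Frobenius.
The square root $\tau$ is induced by $g\mapsto\sigma(g)^{-1}$, and $Z^s\to Z^\phi$ is $\Nm$.

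\section{Local Langlands correspondence}

\subsection{Parameters and base change}
Let $c$ be the pinned Chevalley involution of the dual group $\hat H$, and set $\theta=c\sigma$.
Prasad's group $H^{\op}$ is the unramified group whose $L$-group is $\hat H\rtimes\langle\theta\rangle$.
Let $\ve=(2\rho)(-1)$, a central element of $\hat H$.

Let $\hat Z$ be the stack of continuous homomorphisms from the tame inertia group to $\hat H$, modulo conjugation.
Evaluation at a generator identifies it with the formal completion of $\hat H/\hat H$ along a union of fibers of $\hat H\to\hat H/\!/\hat H$.
Let $\hat U$ be the same stack for the standard Borel subgroup, and set
\[
\hat A=\IndCoh(\hat U\times_{\hat Z}\hat U).
\]
The Frobenius of $F$ acts on $\hat U\to\hat Z$ by an automorphism $\hat s$, through its action on inertia and through $\theta$.
Since $\theta^2=\sigma^2$, its square is the Frobenius $\phi$ attached to $H$ over $E$.
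\textit{We multiply the obvious isomorphism $\hat s^2\cong\phi$ by $\ve$.}
Section \ref{subsec:traces} now gives a square root $\hat\tau$ of $\phi$ on $\hat A$ and a map
\[
bc\colon\Loc_{H^{\op}}=\hat Z^{\hat s}\longrightarrow\Loc_G=\hat Z^{\phi}.
\]
This map restricts a parameter to $W_E$ and multiplies the image of Frobenius by $\ve$.
For $H=\GL_{2m}$ it is the unstable base change attached to the unramified quadratic character of $E^\times$.
Both stacks are classical local complete intersections with $\omega\cong\cO$ \cite[Section 2]{Zhu}.

\subsection{Whittaker sheaves and central sheaves}\label{subsec:whittaker}
Let $J$ be the pro-unipotent radical of the opposite Iwahori subgroup.
Choose a nontrivial additive character of $k_E$ which is \textit{trivial on $k_F$}.
Together with the pinning, it defines a non-degenerate Artin--Schreier sheaf $\psi$ on $J$.
Let $\cW$ be the category of sheaves on $LH$ which are $I^+$-equivariant and monodromic on the left and $(J,\psi)$-equivariant on the right.
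Define $\cW^\vee$ by exchanging the two sides.
Convolution $\cW\otimes\cW^\vee\to A$ makes them dual $A$-modules.
The bi-Whittaker category is
\[
\cB=\cW^\vee\otimes_A\cW=\End_A(\cW)^{\mathrm{rev}}.
\]

Let $V\mapsto S_V$ be the geometric Satake equivalence for $H$.
We normalize its Frobenius structure over $k_F$ by $\sqrt q$, so that it induces the pinned automorphism $\sigma$ of $\hat H$.
\textit{Over $k_E$ we use the square of this structure multiplied by $\ve$.}
This removes the sign $(-1)^{\langle2\rho,\lambda\rangle}$ from the trace function of the intersection complex of highest weight $\lambda$, so that trace functions agree with the classical Satake isomorphism.

In equal characteristic, Gaitsgory's construction \cite{Gai,DT1} gives a monoidal functor
\[
\Rep(\hat H)\otimes A\to A,\qquad V\otimes a\mapsto\Psi(S_V\boxtimes a),
\]
which is the identity on $A$.
Here $\Psi$ denotes nearby cycles at $x=0$ on the following stack.
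It classifies a point $x$ of the affine line, two $H$-bundles near $\{0,x\}$ with $I^+$-level structures at $0$, and an isomorphism between them away from $\{0,x\}$.
So $\Rep(\hat H)$ maps to the center of $A$, and we get a monoidal functor $\zeta\colon\Rep(\hat H)\to\cB$.
It carries a monodromy action of tame inertia and a Frobenius structure over $k_E$.

\begin{thm}[\cite{Bez,DT1,DT2}; \cite{Zhu}, Section 5]\label{thm:Bez}
There is a $\phi$-equivariant monoidal equivalence $A\cong\hat A$ with the following properties.
\begin{itemize}
\item[(1)] The module $\cW$ corresponds $\phi$-equivariantly to $\IndCoh(\hat U)$, and hence $\cB\cong\IndCoh(\hat Z)$.
\item[(2)] The monoidal functor $\zeta$ corresponds to $V\mapsto V\otimes\omega_{\hat Z}$, with its tautological inertia action and Frobenius structure.
\end{itemize}
\end{thm}

\begin{rem}\label{rem:sources}
Properties (1) and (2) are the data from which the equivalence is constructed.
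For unipotent monodromy, see \cite{AB,Bez,CD}.
For arbitrary monodromy, the equivalence is constructed in the Betti setting in \cite{DT1,DT2}.
The \'etale version is \cite[Theorem 5.1]{Zhu}; for its proof, \cite[Remark 5.2]{Zhu} points to a deduction from the Betti case and to forthcoming work.
We take it as given, as does the definition of $\bL$.
Our arguments preserve the direct factor with unipotent monodromy, so the unipotent part of our results needs only the unipotent case.
In characteristic $0$, the equivalence and $\zeta$ are transported from $k_F(\!(t)\!)$ by the comparison of affine Hecke categories \cite[Theorem 1.1]{YZ}.
\end{rem}

\subsection{The categorical correspondence}\label{subsec:LLC}
Keep the notation of (\ref{eq:pattern}).
For a prestack $T$ over $Y\times Y$, let $\langle T\rangle$ be the $\bA$-bimodule of monodromic sheaves on $\bU\times_YT\times_Y\bU$, and set $T^\circ=T\times_{Y\times Y}Y$.
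The functor $p_*d^!$ attached to
\[
\bU\times_YT\times_Y\bU\xleftarrow{\ d\ }\bU\times_YT^\circ\xrightarrow{\ p\ }T^\circ
\]
induces a functor $c_T\colon\Tr(\bA,\langle T\rangle)\to\Shv(T^\circ)$.
The same construction applies to $\hat U\to\hat Z$ and $\IndCoh$.

If $T$ is the graph $Y_\Phi$ of $\Phi$, the source of $c_T$ is $\Tr(\bA,\Phi)$ and $T^\circ=\Isoc_G$.
If $T=Z\times Z$, then $\langle T\rangle=M_\tau\otimes M_\tau$ by the K\"unneth formula for monodromic sheaves.
In this case the source is $\Tr(A,\id)$ and $T^\circ=Z\times_YZ=LH/\Ad LH$.

\begin{thm}\label{thm:LLC}
\begin{itemize}
\item[(1)] \textup{(\cite[Sections 2, 4 and 5]{Zhu})} For $T=Y_\Phi$, these functors are equivalences $\Tr(\bA,\Phi)\cong\Shv^{\tame}(\Isoc_G)$ and $\Tr(\hat A\otimes\hat A,\Phi)\cong\IndCoh(\Loc_G)$.
With Theorem \ref{thm:Bez} they define
\[
\bL\colon\Shv^{\tame}(\Isoc_G)\xrightarrow{\sim}\IndCoh(\Loc_G).
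\]
If $\Gamma=\ind_{J(k_E)}^{H(E)}\psi$ is the Iwahori--Whittaker representation, then $\bL(i_{1*}\Gamma)\cong\cO$.
\item[(2)] \textup{(\cite[Theorem 4.9]{HHZ}, \cite{BNP1})} For $T=Z\times Z$ and $T=\hat Z\times\hat Z$, the functor $c_T$ is fully faithful.
\end{itemize}
\end{thm}

If one omits $\ve$ in section \ref{subsec:whittaker}, then $\bL$ changes by an unramified quadratic twist, and one has to omit $\ve$ from $bc$ as well.

\section{Period sheaf}

\subsection{Haar measure}
The fibers of $h$ are isomorphic to $LH$, so we need to integrate over the loop group.
By a \textit{direct image} along $g\colon T'\to T$ we mean a system of functors $g_\bullet\colon\Shv(T'\times_TS)\to\Shv(S)$, for $S$ over $T$.
We require it to be natural for pullbacks, ind-finitely presented direct images and external products in $S$.
The functors $g_*$ and $g_\flat$ are examples.
Direct images can be composed, and they can be glued along a cover of $T$.

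\begin{lem}\label{lem:Haar}
The diagonal of $Z=BLH$, and hence $h$, has a direct image.
Moreover, let $r\colon LH/\Ad LH\to Z$ be the base change of the diagonal along itself and $\iota$ its unit section.
There is an inversion-invariant sheaf $\delta$ on $LH/\Ad LH$ such that $r_\bullet(\delta\otimes-)\cong\iota^!$, naturally after any base change.
\end{lem}

\begin{proof}
Let $S$ be an affine scheme.
Call a subgroup $K\subset LH\times S$ \textit{small} if it is locally conjugate to a principal congruence subgroup $I_n$, $n\geq1$, of the Iwahori group scheme.
Small subgroups form a directed set under reverse inclusion.
For small $K'\subset K$, the map $v\colon K/K'\to S$ is cohomologically smooth and its fibers are affine spaces.
Hence $l(K/K')=v_*\omega$ is invertible and multiplicative in chains, and
\begin{equation}\label{eq:volume}
v_*\cong l(K/K')\otimes v_\flat,
\end{equation}
where $v_\flat$ is the right adjoint of $v^!$.
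There is a unique system of invertible sheaves $\mu(K)$ on $S$ with $\mu(I_1)=\omega_S$ and with transitive isomorphisms $\mu(K)\cong\mu(K')\otimes l(K/K')$.

We show that $\mu$ can be made invariant under conjugation.
The obstruction is the multiplicative invertible sheaf $g\mapsto\mu(gI_1g^{-1})$ on $LH$.
It has no shift because $H$ is unimodular, and it is trivialized on $I$.
Schubert varieties are simply connected, so it comes from a central extension of the abelian group $\pi_0(LH)$ by $\Lambda^\times$.
The graded pieces of the root subgroups are identified with $\mathbb{G}_a$, compatibly with conjugation by the elements $\varpi^\lambda$.
So the extension splits over the cocharacter lattice, which surjects onto $\pi_0(LH)$.
Thus the extension is commutative, and it splits since $\Lambda^\times$ is divisible.
We fix a splitting.
Now $\mu(K)$ is defined for the small subgroups of the automorphism group of any $LH$-torsor.

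A base change of the diagonal has the form $g\colon T=\mathrm{Isom}(P_1,P_2)\to S$ for two torsors $P_1,P_2$.
For a small subgroup $K$ of $\mathrm{Aut}(P_1)$, set
\[
g_\bullet=\mu(K)\otimes(T/K\to S)_*\,(T\to T/K)_\flat.
\]
By (\ref{eq:volume}), these functors form a constant diagram on the directed set of all $K$.
So they glue to a direct image along the diagonal.

Finally, set $\delta=\varinjlim_K\,\mu(K)^{-1}\otimes\omega_K$.
The transition maps come from the restriction maps $\omega_K\to l(K/K')\otimes\omega_{K'}$.
Then
\[
r_\bullet(\delta\otimes\cF)=\varinjlim_K\,(K\to S)_\flat(\cF|_K).
\]
This maps to $\iota^!\cF$.
The map is an isomorphism if $\cF$ is equivariant under some small subgroup, and such sheaves generate the category.
\end{proof}

\subsection{Definition and basic strata}
Let $T_H$ be the quotient of $LH\times LH$ by the action $y\cdot(b,x)=(yb\sigma^2(y)^{-1},yx\sigma(y)^{-1})$ of $LH$.
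Consider
\begin{equation}\label{eq:corr}
LH/\Ad LH\xleftarrow{\ \lambda\ }T_H\xrightarrow{\ g\ }\Isoc_G,\qquad \lambda(b,x)=x\sigma(x)b^{-1},\quad g(b,x)=b.
\end{equation}
The locus $\lambda=1$ is $\Isoc_H$, on which $g$ is $\Nm$.
Since $g$ is a base change of $h$, we can define the \textit{period sheaf} by
\[
\cP=g_\bullet\lambda^!\delta.
\]
Thus $\cP$ is the direct image of the delta sheaf of $\Isoc_H$.
For $b\in H(\breve F)$, set
\[
X_b=\{x\in H(\breve F)\,;\,x\sigma(x)=b\}.
\]
The group $G_b(F)$ acts on this locally profinite set by $y\cdot x=yx\sigma(y)^{-1}$.
The orbits correspond to the $b'\in B(H)$ with $\Nm(b')=b$, and the stabilizers are the groups $H_{b'}(F)$.

\begin{prop}\label{prop:stalk}
If $b$ is basic, then
\[
i_b^!\cP\cong C_c^\infty(X_b)\cong\bigoplus_{\Nm(b')=b}\ind_{H_{b'}(F)}^{G_b(F)}\1.
\]
\end{prop}

\begin{proof}
Write $\int$ for the direct image along $LH\to\operatorname{Spec}k$, and set $\lambda_b=\lambda(b,\cdot)$.
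By base change, the fiber of $\cP$ at $b$ is
\[
\varinjlim_K\ \mu(K)^{-1}\otimes\int\omega_{\lambda_b^{-1}(K)}.
\]
As $b$ is basic, the small subgroups stable under $\Ad(b)\sigma^2$ are cofinal.
For such $K$, set $K_b=K\cap G_b(F)$.
Lang's theorem for $\Ad(b)\sigma^2$ gives $\lambda_b^{-1}(K)\cong K\times^{K_b}X_b$.

Every $x\in X_b$ is basic for $H$, so the small subgroups stable under $\sigma_x=\Ad(x)\sigma$ are cofinal too.
For these, Lang's theorem for $\sigma_x$ shows that the orbit $K\cdot x$ is the coset $Kx$, and that $Kx\cap X_b=K_b\cdot x$.
In particular, open subgroups of $G_b(F)$ have open orbits on $X_b$.
Hence $\lambda_b^{-1}(K)$ is the disjoint union of the open and closed pieces $K\cdot x$, $x\in K_b\backslash X_b$.

These decompositions are compatible as $K$ shrinks.
Therefore the fiber of $\cP$ is the space of compactly supported sections of a $G_b(F)$-equivariant sheaf on $X_b$, whose stalk at $x$ is
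\[
\varinjlim_{K=\sigma_x(K)}\mu(K)^{-1}\otimes\int\omega_{Kx}.
\]
Each term is $\Lambda$, because $\int\omega_{Kx}=\mu(K)$.
If $K'$ is normal in $K$, the transition map is induced by the map $y\mapsto y\sigma_x(y)$ of $K/K'$ near $y=1$.
This map is \'etale on a smooth model over $k_F$, so it preserves the fundamental class and the transition map is the identity.
For general $K'\subset K$, compare both groups with a smaller one which is normal in $K$.
Finally, $H_x(F)$ acts on the cosets $Kx$ and on the groups $K$ through the same conjugation, so it acts trivially on the stalk.
The sheaf is therefore the trivial equivariant sheaf of rank one on each orbit.
\end{proof}

\subsection{The classes of the two square roots}

\begin{prop}\label{prop:class}
The modules $M_\tau$ and $M_{\hat\tau}$ are dualizable.
Under the equivalences of Theorem \ref{thm:LLC} (1), we have
\[
[M_\tau,\tau]\cong\cP^{\tame},\qquad [M_{\hat\tau},\hat\tau]\cong bc_*\cO.
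\]
\end{prop}

\begin{proof}
We use the notation of section \ref{subsec:LLC}.

\underline{Step 1.}
The bar construction which defines $c_T$ consists of correspondences over $T$.
Hence $c_T$ commutes with pullbacks and direct images in $T$.
Call a sheaf on $T^\circ$ \textit{negligible} if it is right orthogonal to the image of $c_T$.
This image is generated by that of $p_*d^!$.
The map $d$ is a pro-unipotent torsor.
The map $p$ is a torus torsor followed by an ind-proper map, so on monodromic sheaves $p_*$ is left adjoint to $p^!$ up to a shift.
Thus $\cF$ is negligible if and only if
\begin{equation}\label{eq:negligible}
\Av\,d_\flat\,p^!\cF=0.
\end{equation}
These three functors commute with pullbacks in $T$ and with the direct images of Lemma \ref{lem:Haar}.
So both operations preserve negligible sheaves.

\underline{Step 2.}
Let $M$ and $M^\vee$ be the category of monodromic sheaves on $Q$, regarded as a left and as a right $\bA$-module.
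Restriction to the diagonal followed by $h_\bullet$ gives
\[
e\colon M\otimes M^\vee=\langle Z\times Z\rangle\to\langle Z\rangle\to\langle Y\rangle=\bA.
\]
We construct the unit.
A sheaf $\cF$ on $Z\times_YZ$ acts $\bA$-linearly on $M$ by
\[
\cF\star m=\mathrm{pr}_{2\bullet}(p^!\cF\otimes\mathrm{pr}_1^!m),\qquad \mathrm{pr}_i\colon Q\times_{\bU}Q\to Q.
\]
By Lemma \ref{lem:Haar}, $\delta$ acts as the identity.

A negligible sheaf acts as zero.
Indeed, after pullback from $Q$ to $LH$, the action is $\int\cF(x,y)\otimes m(x)\,dx$.
The sheaf $m$ is $I^+\times I^+$-equivariant and monodromic, and the integral is invariant under $I\times I$.
So we may replace $\cF$ by its average in $x$ over $I^+\times I^+$, followed by $\Av$.
Since $\cF$ is invariant under the diagonal action, the result is the pullback of (\ref{eq:negligible}).

By Theorem \ref{thm:LLC} (2), there are $u\in M^\vee\otimes_{\bA}M$ and a map $c_{Z\times Z}(u)\to\delta$ with negligible cone.
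By base change, the composite
\[
M\xrightarrow{\id\otimes u}M\otimes M^\vee\otimes_{\bA}M\xrightarrow{e\otimes\id}M
\]
is the action of $c_{Z\times Z}(u)$.
It is therefore the action of $\delta$, which is the identity.
The same argument applies to $M^\vee$.
Hence $(u,e)$ is a duality datum.

\underline{Step 3.}
The functor $e\circ(\tau\otimes\id)$ is given by the correspondence $Z\times Z\leftarrow Z\to Y_\Phi$, where the first map is the graph of $s$ and the second is $h$.
Apply $T\mapsto T^\circ$.
A point of the middle term is a point $z$ with isomorphisms $x\colon sz\to z$ and $x'\colon s^2z\to sz$.
Its image in $\Isoc_G$ is $b=xx'$.
Its image in $Z\times_YZ$ is $\sigma(x)x'^{-1}$, which is conjugate by $x$ to $x\sigma(x)b^{-1}$.
So we obtain the correspondence (\ref{eq:corr}).

By Step 1, applying $g_\bullet\lambda^!$ to $c_{Z\times Z}(u)\to\delta$ gives a map $c_{Y_\Phi}[M,\tau]\to\cP$ with negligible cone.
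Its source is tame and its cone is right orthogonal to all tame sheaves.
This proves the first isomorphism.

\underline{Step 4.}
The same argument applies to $\hat U\to\hat Z$.
Here all the maps have direct images in $\IndCoh$, we take $\delta=\iota_*\omega$, and $\Av$ is omitted.
The map $p$ is proper.
The map $d$ is quasi-smooth, and the right adjoint of $d^!$ is $d_*$ up to a shift, since $\hat U$ has trivial canonical bundle.
A sheaf $\cF$ acts through the kernel $d_*p^!\cF$ on $Q\times Q$, so negligible sheaves act as zero.
In Step 3, base change gives $g_*\lambda^!\iota_*\omega=bc_*\omega$, and $\omega\cong\cO$ on $\Loc_{H^{\op}}$.
\end{proof}

\section{Inversion and the Chevalley involution}
We identify $A$ with $\hat A$ by Theorem \ref{thm:Bez}, so that $\tau$ and $\hat\tau$ are square roots of the same automorphism.
The aim of this section is the following result.

\begin{thm}\label{thm:modules}
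The pairs $(M_\tau,\tau)$ and $(M_{\hat\tau},\hat\tau)$ are equivalent as $\bA$-modules with a $\Phi$-semilinear endofunctor.
\end{thm}

\subsection{Satake category}
In this subsection $F$ has equal characteristic.
Let $\sw$ be the anti-automorphism of the Satake category induced by inversion.
Using the commutativity constraint of $\Rep(\hat H)$, we regard $c$ as an anti-automorphism as well.
The next lemma is a variant of known results (\cite{LY}, \cite[Proposition VI.12.1]{FS}).
We give the proof because the sign of $\kappa^2$ matters.

\begin{lem}\label{lem:Satake}
There is a monoidal isomorphism $\kappa\colon\sw(S_V)\cong S_{cV}$ which commutes with Frobenius and satisfies $\kappa^2=\id$.
\end{lem}

\begin{proof}
The equivariant cohomology of $S=S_V$ is a bimodule over $H^*(BH)$.
Its specializations on the left and on the right are the same quotient, namely the fiber functor $H^*(S)$; see \cite[Sections 2.3 and 2.4]{Zhu17}.
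So inversion induces a graded isomorphism $\gamma\colon H^*(\sw S)\cong H^*(S)$.
It commutes with Frobenius and satisfies $\gamma^2=\id$.
Under the K\"unneth isomorphisms, it turns $\sw(S*S')\cong\sw S'*\sw S$ into the exchange of factors with the Koszul sign.
Let $\mathbf{e}$ be the first Chern class of the determinant line bundle of the adjoint representation.
Inversion sends this bundle to its inverse, so $\gamma$ anticommutes with $\mathbf{e}$.

Multiply $\gamma$ in degree $j$ by $\nu(j)=(-1)^{j(j-1)/2}$.
We have
\[
\nu(i+j)=(-1)^{ij}\nu(i)\nu(j),\qquad \nu(j+2)=-\nu(j),\qquad \nu(j)^2=1.
\]
Hence the new isomorphism is compatible with the exchange of factors without sign, and it commutes with $\mathbf{e}$.
It is still involutive and commutes with Frobenius.
By Tannaka duality, it identifies $\sw$ with the functor induced by an automorphism of $\hat H$.
This automorphism preserves the grading and $\mathbf{e}$, which determine the pinning.
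It sends every irreducible representation to its dual.
So it is $c$.
\end{proof}

\subsection{Bi-Whittaker category}
Our character of $k_E$ is trivial on $k_F$, so $\sigma^*\psi\cong\psi^{-1}$.
Therefore $g\mapsto\sigma(g)^{-1}$ preserves the pair $(J,\psi)$.
It exchanges $\cW$ and $\cW^\vee$, compatibly with their pairing.
In other words, $\tau$ extends to a square root of $\phi$ on the monoidal category of matrices
\begin{equation}\label{eq:matrix}
\begin{pmatrix}A&\cW\\ \cW^\vee&\cB\end{pmatrix},
\end{equation}
which preserves the two diagonal entries.
So does $\hat\tau$, because by Theorem \ref{thm:Bez} (1) this is the convolution category of $\hat U\sqcup\hat Z\to\hat Z$.

\begin{lem}\label{lem:biWhittaker}
The restrictions of $\tau$ and $\hat\tau$ to $\cB$ are isomorphic as square roots of $\phi$.
\end{lem}

\begin{proof}
We first reduce to equal characteristic.
The neutral block of $A$ is the monoidal colimit of the finite Hecke categories of the reductive quotients of the standard parahoric subgroups; see \cite[Section 1.6]{LNVY}.
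The whole of $A$ is obtained by adjoining the monodromic sheaves on $N_{LH}(I)/I^+$, a group which acts on this diagram.
The modules $\cW,\cW^\vee$ and their pairing are induced from the finite Hecke category of $H_k$.
These finite dimensional groups are the same for $F$ and $k_F(\!(t)\!)$, and the comparison of Remark \ref{rem:sources} identifies the categories built from them.
Frobenius and inversion act on the diagram of groups, so the comparison commutes with $\tau$.

The stack which defines $\Psi$ is defined over $k_F$.
The exchange of the two bundles is an involution of it over the affine line, and it reverses the convolution diagrams.
By functoriality of nearby cycles, we get a monoidal isomorphism
\[
\tau\,\Psi(S\boxtimes a)\cong\Psi(\sw\sigma(S)\boxtimes\tau(a)).
\]
It respects the monodromy, with Frobenius acting on the inertia group.
Combining it with Lemma \ref{lem:Satake} and acting on $\cW$, we obtain a monoidal isomorphism
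\begin{equation}\label{eq:central}
\tau\,\zeta(V)\cong\zeta(\theta V)
\end{equation}
which respects the monodromy in the same sense.
Since $\kappa$ is involutive and commutes with Frobenius, the square of (\ref{eq:central}) is the square of the Frobenius structure over $k_F$.
This is $\ve$ times the Frobenius structure over $k_E$.

By Theorem \ref{thm:Bez} (2) and the definition of $\hat s^2\cong\phi$, the functor $\hat\tau$ has an isomorphism (\ref{eq:central}) with the same properties.
So we have a monoidal isomorphism $\beta\colon\tau\circ\zeta\cong\hat\tau\circ\zeta$.
It is natural for morphisms of representations and for the tautological automorphisms $x_V$ given by a generator of inertia.
It is also compatible with the two identifications of the squares with $\phi$.

It remains to extend $\beta$ to $\cB$.
Let $\mathcal{C}$ be the additive category of the bundles $V\otimes\cO$ on $\hat H/\hat H$.
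By the Peter--Weyl theorem, every morphism in $\mathcal{C}$ is a sum of composites
\[
V\longrightarrow R^\vee\otimes R\otimes V\xrightarrow{1\otimes x_R\otimes1}R^\vee\otimes R\otimes V\longrightarrow V',
\]
whose outer maps come from $\Rep(\hat H)$.
Thus $\beta$ is natural on $\mathcal{C}$.
No higher compatibility is needed, as there are no negative Ext groups between the objects $V\otimes\omega$.
The objects of $\mathcal{C}$ are compact projective generators of $\QCoh(\hat H/\hat H)$, so $\beta$ extends uniquely to this category.
Finally, the monoidal functor $\QCoh(\hat H/\hat H)\to\IndCoh(\hat Z)=\cB$ has a fully faithful left adjoint, so it is a localization and $\beta$ descends uniquely to $\cB$.
By uniqueness, the compatibility with the squares persists.
\end{proof}

\subsection{Reconstruction of the module}

\begin{proof}[Proof of Theorem \ref{thm:modules}]
Let $t$ be $\tau$ or $\hat\tau$.
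By Lemma \ref{lem:biWhittaker}, it suffices to recover $(M_t,t)$ from the restriction of $t$ to $\cB$, by a procedure which is the same in both cases.

Set $\bW=\cW\otimes\cW$, $\bB=\cB\otimes\cB$ and $N=\bW^\vee\otimes_{\bA}M_t$.
Using the product in (\ref{eq:matrix}), we have an equivalence
\[
N\xrightarrow{\sim}\cB,\qquad w_1\otimes w_2\otimes m\mapsto w_1\,m\,t(w_2).
\]
Under it, $b_1\otimes b_2\in\bB$ acts by $n\mapsto b_1n\,t(b_2)$.
The semilinear endofunctor of $N$ becomes $t$, since $\phi(w_2)t(m)t(w_1)=t(w_1m\,t(w_2))$.
Hence $N$ depends only on $t|_{\cB}$.
So does the $\bA$-module $M'=\bW\otimes_{\bB}N$ with its semilinear endofunctor.

The counit $j\colon M'\to M_t$ is $\bA$-linear and equivariant.
As a plain functor, it is the pairing $\cW\otimes_{\cB}\cW^\vee\to A$.
Let $\hat B$ be the standard Borel subgroup and $\mathrm{St}=\hat B/\hat B\times_{\hat H/\hat H}\hat B/\hat B$.
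By \cite{BFN}, $j$ is the embedding $\QCoh(\mathrm{St})\to\IndCoh(\mathrm{St})$, restricted to the sheaves supported over $\hat Z$.
Its right adjoint $j^R$ is continuous and identifies the compact objects of $M_t$ with the coherent complexes in $M'$.
It is equivariant, and it is $\bA$-linear because $\bA$ is generated by dualizable objects.

We now describe the coherent complexes in terms of $N$.
Call $w\in\cW^\vee$ \textit{perfect} if $bw$ is compact for every compact $b\in\cB$, and similarly for $\cW$.
The functor $t$ matches the perfect objects of $\cW^\vee$ and $\cW$.
We claim:
\begin{quote}
An object $m\in M'$ is coherent if and only if its pairing with $w_1\otimes w_2$ is a compact object of $N$ for all perfect $w_1,w_2\in\cW^\vee$.
\end{quote}
This pairing is the direct image of $w_1\otimes m\otimes t(w_2)$ under the projective morphism $\mathrm{St}\to\hat H/\hat H$.

Suppose that $m$ is coherent.
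Then it is supported over finitely many points of $\hat H/\!/\hat H$.
Let $b\in\cB$ be the Koszul complex of sufficiently high powers of equations of these points.
Then $m$ is a retract of $b\otimes m\otimes b$.
The objects $bw_1$ and $t(w_2)b$ are compact, so they are perfect complexes on the smooth stack $\hat B/\hat B$.
Hence $w_1\otimes m\otimes t(w_2)$ is coherent, and so is its direct image.

Conversely, the twists of $\omega_{\hat U}$ by line bundles are perfect.
If $m$ satisfies the condition, all its twists by powers of a relatively very ample line bundle have coherent direct image.
By Beilinson's resolution of the diagonal of projective space, $m$ is coherent.
This proves the claim.

Thus $M_t$ is the ind-completion of a full subcategory of $M'$ which is defined in terms of $N$ alone.
The semilinear endofunctor and the action of the compact objects of $\bA$ are restricted from $M'$.
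They determine the pair $(M_t,t)$, since $\bA$ is compactly generated and unitality of an action is a property.
\end{proof}

\section{Main theorem}

\begin{thm}\label{thm:main}
We have $\bL(\cP^{\tame})\cong bc_*\cO_{\Loc_{H^{\op}}}$.
Consequently, for basic $b\in B(G)$, the depth zero part of $C_c^\infty(X_b)$ is isomorphic to $i_b^!\,\bL^{-1}(bc_*\cO)$.
\end{thm}

\begin{proof}
By Theorem \ref{thm:modules}, the classes $[M_\tau,\tau]$ and $[M_{\hat\tau},\hat\tau]$ correspond under the equivalence of traces which defines $\bL$.
By Proposition \ref{prop:class}, they are $\cP^{\tame}$ and $bc_*\cO$.
The second assertion follows from Proposition \ref{prop:stalk}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
Regard $i_b^!$ as a functor from tame sheaves to depth zero representations, and let $i_{b\flat}$ be its right adjoint.
The sheaf in the statement is $\cF_\pi=\bL(i_{b\flat}\pi^\vee)$.
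The elements $b'$ are basic.
They are finite in number, because the kernel of $1+\sigma\colon\pi_1(H)_\sigma\to\pi_1(H)_{\sigma^2}$ is killed by $2$.
All the groups are unimodular, so Frobenius reciprocity gives
\[
\bigoplus_{b'}\Ext^i_{H_{b'}(F)}(\pi,\1)\cong\Ext^i_{G_b(F)}(C_c^\infty(X_b),\pi^\vee).
\]
We may replace $C_c^\infty(X_b)$ by its depth zero part.
Now apply Theorem \ref{thm:main} and adjunction.
\end{proof}

\begin{rem}
Suppose that a parameter $\varphi$ with finite centralizer $S_\varphi$ is an isolated point of $\Loc_G$.
At this point $bc_*\cO$ is the representation $\bigoplus_{\varphi'}\ind_{S_{\varphi'}}^{S_\varphi}\1$, where $\varphi'$ runs over the parameters of $H^{\op}$ with base change $\varphi$.
An irreducible representation $\xi$ of $S_\varphi$ occurs in it $\sum_{\varphi'}\dim\xi^{S_{\varphi'}}$ times.
This is the kind of expression which appears in \cite[Conjecture 2]{Pra}.
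\end{rem}

We next recover the degree of base change.
Let $\mathfrak{Z}$ and $\mathfrak{Z}^{\op}$ be the rings of global functions on $\Loc_G$ and $\Loc_{H^{\op}}$.
By Theorem \ref{thm:LLC}, the finitely generated projective representation $\Gamma$ has endomorphism ring $\mathfrak{Z}$.
Its irreducible quotients are the depth zero representations which are generic for our Whittaker datum.
For such a quotient $\pi$, the $\mathfrak{Z}$-module $\Hom(\Gamma,\pi)$ is simple, so it is a character $\Lambda_\pi$.

\begin{cor}\label{cor:generic}
There is an isomorphism of $\mathfrak{Z}$-modules $\Hom_{G(F)}(\Gamma,C_c^\infty(X_1))\cong\mathfrak{Z}^{\op}$.
For an irreducible quotient $\pi$ of $\Gamma$, we have
\[
\sum_{\Nm(b')=1}\dim\Hom_{H_{b'}(F)}(\pi^\vee,\1)\leq\dim\,(\mathfrak{Z}^{\op}\otimes_{\mathfrak{Z}}\Lambda_\pi).
\]
Equality holds if $\pi$ is the only irreducible representation with its cuspidal support.
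\end{cor}

\begin{proof}
The first space is $\Hom(i_{1*}\Gamma,\cP^{\tame})=\Hom(\cO,bc_*\cO)$.
Let $R$ be the right adjoint of the exact functor $\Hom(\Gamma,-)$ from representations to $\mathfrak{Z}$-modules.
Then $\pi$ embeds in $R(\Lambda_\pi)$.
The two sides of the inequality are the dimensions of the spaces of maps from $C_c^\infty(X_1)$ to $\pi$ and to $R(\Lambda_\pi)$.

The Bernstein center acts on $R(\Lambda_\pi)$ by the character of $\pi$.
So under the last assumption, all its irreducible subquotients are isomorphic to $\pi$.
Since $\Hom(\Gamma,R(\Lambda_\pi))=\Lambda_\pi$ has dimension one, we get $R(\Lambda_\pi)=\pi$.
\end{proof}

Finally, let $H=\GL_{2m}$, so that $H^{\op}=\mathrm{U}_{2m}$.
Let $\eta$ be the line bundle on $\Loc_{\mathrm{U}_{2m}}$ attached to the character $\det$ of $\hat H$.
Since $\theta$ inverts $\det$, we have $\eta^{\otimes2}\cong\cO$.
The centralizer of a parameter acts on the fiber of $\eta$ by the determinant, which is the quadratic character used in \cite{Suz}.

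\begin{cor}\label{cor:quaternion}
The depth zero part of $C_c^\infty(\GL_{2m}(E)/\GL_m(D))$ is $i_1^!\,\bL^{-1}(bc_*\eta)$.
Hence, for every irreducible depth zero representation $\pi$ of $\GL_{2m}(E)$ and every $i\geq0$,
\begin{align*}
\Ext^i_{\GL_{2m}(F)}(\pi,\1)&\cong\Ext^i(bc_*\cO,\cF_\pi),\\
\Ext^i_{\GL_m(D)}(\pi,\1)&\cong\Ext^i(bc_*\eta,\cF_\pi).
\end{align*}
Corollary \ref{cor:generic} holds for $\GL_m(D)$ with $\mathfrak{Z}^{\op}$ replaced by $H^0(\Loc_{\mathrm{U}_{2m}},\eta)$.
\end{cor}

\begin{proof}
For the scalar matrices $b=1$ and $b=\varpi$, we have $G_b(F)=\GL_{2m}(E)$.
The map $1+\sigma$ is injective on $\pi_1(H)=\mathbb{Z}$, so $X_b$ is a single orbit.
For $b=1$ the stabilizer is $\GL_{2m}(F)$.
The set $X_\varpi$ contains the block diagonal matrix with blocks $\left(\begin{smallmatrix}0&\varpi\\1&0\end{smallmatrix}\right)$, whose stabilizer is $\GL_m(D)$.

Multiplication by $\varpi$ is an automorphism of $\Isoc_G$ which identifies the two strata.
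On tame sheaves it is the action of the central sheaf attached to $\det^{\pm1}$, the sign depending on conventions.
By Theorem \ref{thm:Bez} (2), it corresponds under $\bL$ to tensoring with the line bundle $\det^{\pm1}$.
For either sign, this bundle pulls back to $\eta$.
The assertions now follow from Theorem \ref{thm:main} and the projection formula, by the arguments above.
\end{proof}

\begin{rem}
The corollary explains why the converse of Suzuki's theorem fails.
Take $m=1$ and $\pi=\chi\times\chi$, with $\chi$ tame and trivial on $F^\times$.
Near the corresponding parameter, $\Loc_{\mathrm{U}_2}$ is \'etale locally the adjoint quotient $\mathrm{SO}_2/\mathrm{O}_2$, and the sections of $\eta$ are $(y-y^{-1})\Lambda[y+y^{-1}]$.
They all vanish at the parameter, because the character $\eta$ is nontrivial there.
Nevertheless this module has a nonzero fiber, and so $\pi$ is $D^\times$-distinguished.
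\end{rem}

\end{document}
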